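\documentclass[a4paper,11pt,twoside]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\lam}{\lambda}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\sig}{\sigma}
\newcommand{\sub}{\subset}

\title{A group with a convex geodesic bicombing and\\
no quasi-isometric embedding into a $\CAT(0)$ space}
\author{Claude}
\date{Autonomous unpublished manuscript}



\begin{document}

\maketitle

\begin{abstract}
We construct a group that acts properly and cocompactly on a
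three-dimensional injective polyhedral complex, preserving a consistent convex
geodesic bicombing, and that admits no quasi-isometric embedding into any
$\CAT(0)$ space or any proper cocompact Busemann space. The group is Helly,
hence biautomatic, and has an explicit presentation with $18$ generators.
Thus convex bicombings yield large scale geometries of groups that do not
occur in $\CAT(0)$ spaces, even as subsets. The obstruction is a flat plane
theorem: every proper cocompact space with a bicombing into which the group
embeds quasi-isometrically contains a normed plane that is not strictly convex.
\end{abstract}


\section{Introduction}

Nonpositive curvature of a metric space can be expressed by convexity
conditions of different strengths. The $\CAT(0)$ inequality~\cite{BriH}
implies Busemann's condition that the distance between any two constant speed
geodesics is a convex function. One may go further and ask for convexity
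only along a chosen family of geodesics. For normed spaces the three conditions
single out the Euclidean, the strictly convex, and all norms. In finite
dimensions this distinction is invisible up to bi-Lipschitz equivalence, and
it is natural to ask whether the same holds, up to quasi-isometry, for proper
spaces with a proper and cocompact group action. We show that it does not,
even if quasi-isometries are replaced by quasi-isometric embeddings.

We use the terminology of Descombes and Lang~\cite{DesL2}. A {\em bicombing}
$\sig$ on a metric space $X$ assigns to all $x,y \in X$ a curve
$\sig_{xy} \colon [0,1] \to X$ such that
\begin{enumerate}
\item[\rm (i)]
$\sig_{xy}$ is a constant speed geodesic from $x$ to $y$;
\item[\rm (ii)]
$\sig_{yx}$ is the reverse of $\sig_{xy}$;
\item[\rm (iii)]
$d(\sig_{xy}(t),\sig_{x'y'}(t)) \le (1-t)\,d(x,x') + t\,d(y,y')$
for all $x,y,x',y'$ and $t$.
\end{enumerate}
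It is {\em consistent} if every subsegment of a chosen geodesic is, after
affine reparametrization, again a chosen geodesic. The left side of~(iii)
is then convex in $t$. Much of the theory of $\CAT(0)$ groups extends to groups
acting properly and cocompactly on proper spaces with an equivariant consistent
bicombing. This includes the construction of a boundary~\cite{DesL1},
the Flat Plane and Flat Torus Theorems~\cite{DesL2}, and the passage from
quasi-flats to flats~\cite{Des}. The class contains all hyperbolic
groups~\cite{Lan,DesL1} and, more generally, all {\em Helly groups}. These are
the groups acting properly and cocompactly on a connected, locally finite graph
in which pairwise intersecting balls always have a common
vertex~\cite{ChaCGHO}.

Our main result is the following.

\begin{Thm}[No embedding] \label{Thm:main}
There is a group $\Gam$ acting freely, properly, and cocompactly by isometries
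on a proper, injective, three-dimensional polyhedral complex $X$ with a
$\Gam$-equivariant consistent bicombing, such that:
\begin{enumerate}
\item[\rm (1)]
$\Gam$ admits no quasi-isometric embedding into a $\CAT(0)$ space. In fact,
no asymptotic cone of\/ $\Gam$ admits a bi-Lipschitz embedding into a
$\CAT(0)$ space.
\item[\rm (2)]
$\Gam$ admits no quasi-isometric embedding into a proper Busemann space with
cocompact isometry group.
\end{enumerate}
Moreover, $\Gam$ is a Helly group and hence biautomatic.
\end{Thm}

In~(1) the target need not be proper, finite dimensional, or cocompact, and
no equivariance is assumed. It follows that $\Gam$ does not embed
quasi-isometrically into a finite product of geodesic hyperbolic spaces, or into
a geodesic coarse median space of finite rank such as a mapping class group.
Indeed, the asymptotic cones of these spaces are bi-Lipschitz equivalent to
$\CAT(0)$ spaces~\cite{Bow2,Bow3}.

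The question whether all Helly groups are $\CAT(0)$ groups is listed
in~\cite{Hae}. A negative answer follows from the recent preprint~\cite{OAI},
which constructs a hyperbolic group with no geometric $\CAT(0)$ action.
That obstruction concerns the action, since every hyperbolic group is
quasi-isometric to a convex subset of a real hyperbolic space~\cite{BonS}.
The same is true of the familiar obstructions for graph manifold groups and
mapping class groups, as these groups are quasi-isometric to $\CAT(0)$
spaces~\cite{KapL,Pet}. Groups with no quasi-isometric embedding into a
$\CAT(0)$ space are known, for instance the integral Heisenberg
group~\cite{Pau}. To our knowledge, however, none was known among biautomatic
groups or among groups acting geometrically on a space with a bicombing.

Theorem~\ref{Thm:main} rests on an existence result for flats. Following
Wenger~\cite{Wen}, call a compact metric space an {\em asymptotic subset} of a
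metric space $Y$ if it is the Gromov--Hausdorff limit of spaces
$(S_k,R_k^{-1}d)$, where $S_k \sub Y$ and $R_k \to \infty$.

\begin{Thm}[Normed plane] \label{Thm:plane}
Suppose that the group $\Gam$ of Theorem~\ref{Thm:main} embeds
quasi-isometrically into a metric space $Y$. Then there is a normed plane
that is not strictly convex and whose unit ball is an asymptotic subset of\/
$Y$. If\/ $Y$ is proper, has a bicombing, and has cocompact isometry group,
then $Y$ contains an isometric copy of this plane.
\end{Thm}

The starting point of the construction is Gersten's observation~\cite{Ger}
that, if $v,z$ generate a free abelian group of rank two in a $\CAT(0)$ group,
then $v$, $vz$, and $vz^{-1}$ cannot all be conjugate. In the plane with the
maximum norm, the three corresponding vectors $(1,0)$ and $(1,\pm 1)$ do have
equal length. However, the usual way to glue injective spaces is along gated
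subsets~\cite{Mie2}, and the diagonals of this plane are gated whereas the
coordinate axes are not. We therefore identify only diagonals. All of them are
made parallel to one periodic line. We arrange that this line has further
parallels, at distance comparable to $q$ for arbitrarily large $q$, that are
composed of segments of length $q$ of {\em coordinate axes}.
These parallels come from a complete square complex with an anti-torus in the
sense of Wise~\cite{Wis}. The complex we use is of the kind associated with
bireversible automata for the lamplighter group $(\Z/3\Z) \wr \Z$,
see~\cite{BonDR,NowOP}. An embedding into a $\CAT(0)$ space must stretch some
diagonal more than the axis between the diagonals, and the parallels allow us to
iterate this gain indefinitely. The iteration is modeled on the well-known
argument for Laakso and diamond graphs~\cite{Laa,LanP,NewR}.

We fix some terminology. A metric space is {\em injective} if and only if it is
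{\em hyperconvex}: any closed balls $B(p_\alpha,r_\alpha)$ with
$d(p_\alpha,p_\beta) \le r_\alpha + r_\beta$ for all $\alpha,\beta$ have a common
point (see Proposition~2.3 in~\cite{Lan}). In a proper space it suffices to
check finite families. We write $I(p,p')$ for the set of points $m$ with
$d(p,m) + d(m,p') = d(p,p')$. A subset $C \sub X$ is {\em gated} if every
$p \in X$ has a {\em gate} $\bar p \in C$, meaning that
$d(p,c) = d(p,\bar p) + d(\bar p,c)$ for all $c \in C$. A gated subset of a gated
subset is gated. By a {\em tree} we mean a locally finite simplicial tree
with edges of length one, and a tree in $X$ is understood to be
isometrically embedded.

In Sect.~\ref{Sect:gated} we collect three facts on gluing injective spaces.
The space $X$ and the group $\Gam$ are constructed in Sect.~\ref{Sect:complex}.
Sect.~\ref{Sect:parallel} contains the identity in $\Gam$ that describes the
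parallels just mentioned. Together with the Flat Torus Theorem, it already shows
that $\Gam$ is not a subgroup of any Busemann group.
Theorems~\ref{Thm:main} and~\ref{Thm:plane} are proved in
Sect.~\ref{Sect:planes} by metric differentiation. In Sect.~\ref{Sect:dist}
we give an elementary quantitative version: embedding the ball of radius $R$ in
$\Gam$ into a $\CAT(0)$ space requires distortion at least a constant
times $\sqrt{\log R/\log\log R}$.

Two limits of Theorem~\ref{Thm:main} should be noted. First, part~(2) fails for
arbitrary Busemann spaces, because every separable metric space has a
bi-Lipschitz embedding into a strictly convex Banach space. Second,
``quasi-isometric'' cannot be replaced by ``coarse'' in~(1). The group $\Gam$ is
the fundamental group of a finite graph of cocompactly cubulated groups, so it
has finite asymptotic dimension and embeds coarsely into Hilbert space
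(see~\cite{Wri,BelD}).


\section{Gated trees} \label{Sect:gated}

The facts in this section are known. For gluings along general gated subsets,
see Miesch~\cite{Mie2}. We include the short proofs in the cases we need.

\begin{Lem} \label{Lem:gated}
Let $X$ be a proper injective metric space, and let $C \sub X$ be a non-empty
closed set such that $I(c,c') \sub C$ for all $c,c' \in C$. Then $C$ is gated.
\end{Lem}

\begin{proof}
Given $p \in X$, let $\bar p$ be a nearest point in $C$, and let $c \in C$.
There are balls centered at $p,\bar p,c$ such that the sum of any two radii
equals the distance between the respective centers. A common point $m$ of these
balls lies in $I(p,\bar p) \cap I(p,c) \cap I(\bar p,c)$. Hence $m \in C$, and
$m \in I(p,\bar p)$ forces $m = \bar p$. Thus $\bar p \in I(p,c)$.
\end{proof}

\begin{Lem} \label{Lem:gluing}
Let $X$ be obtained by gluing two injective metric spaces $X_1,X_2$ along
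a tree $T$ that is gated in both. Then $X$ is injective, and $X_1,X_2$ are
isometrically embedded and gated in $X$.
\end{Lem}

\begin{proof}
For $p \in X_k$, let $\bar p \in T$ be its gate in $X_k$. The metric of $X$
extends those of $X_1$ and $X_2$, and for $p_1 \in X_1$ and $p_2 \in X_2$,
\begin{equation} \label{eq:glued}
d(p_1,p_2) = \inf_{t \in T} \bigl( d(p_1,t) + d(t,p_2) \bigr)
= d(p_1,\bar p_1) + d(\bar p_1,\bar p_2) + d(\bar p_2,p_2).
\end{equation}
Hence $\bar p_2$ is a gate for $p_2$ in $X_1$, and vice versa.

Let balls $B(p_\alpha,r_\alpha)$ be given with
$d(p_\alpha,p_\beta) \le r_\alpha + r_\beta$ for all $\alpha,\beta$. Partition
the index set into $J_1$ and $J_2$ so that $p_\alpha \in X_k$ for
$\alpha \in J_k$, and put $\rho_\alpha := r_\alpha - d(p_\alpha,\bar p_\alpha)$.
By~\eqref{eq:glued}, the inequality
\begin{equation} \label{eq:traces}
d(\bar p_\alpha,\bar p_\beta) \le \rho_\alpha + \rho_\beta
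\end{equation}
holds whenever $\alpha \in J_1$ and $\beta \in J_2$. Suppose that it fails
both for some $\alpha,\alpha' \in J_1$ and for some $\beta,\beta' \in J_2$,
where equal indices are allowed. Then
$d(\bar p_\alpha,\bar p_{\alpha'}) + d(\bar p_\beta,\bar p_{\beta'})$ exceeds
$\rho_\alpha + \rho_{\alpha'} + \rho_\beta + \rho_{\beta'}$, and hence it exceeds
each of
\[
d(\bar p_\alpha,\bar p_\beta) + d(\bar p_{\alpha'},\bar p_{\beta'}), \qquad
d(\bar p_\alpha,\bar p_{\beta'}) + d(\bar p_{\alpha'},\bar p_\beta).
\]
This contradicts the four-point inequality in $T$. So we may assume
that~\eqref{eq:traces} holds for all pairs in $J_2$; in particular
$\rho_\beta \ge 0$ for $\beta \in J_2$. For $\alpha \in J_1$ and $\beta \in J_2$
we also have $d(p_\alpha,\bar p_\beta) \le r_\alpha + \rho_\beta$. Since $X_1$ is
injective, the balls $B(p_\alpha,r_\alpha)$, $\alpha \in J_1$, and
$B(\bar p_\beta,\rho_\beta)$, $\beta \in J_2$, have a common point in $X_1$.
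This point lies in all the given balls.
\end{proof}

\begin{Lem} \label{Lem:product}
The product $T \times T'$ of two trees, with the $l_1$-metric, is injective.
The product of two subtrees is gated in it.
\end{Lem}

\begin{proof}
The second assertion follows by taking gates in each factor. The unit
$l_1$-square is injective, being a $1$-Lipschitz retract of
$(\R^2,\|\cdot\|_1) \cong (\R^2,\|\cdot\|_\infty)$. Let $T,T'$ be finite.
Adding the edges of $T$ one at a time, we see from Lemma~\ref{Lem:gluing} that
$T \times [0,1]$ is injective. Adding then the edges of $T'$ one at a time, we
get the same for $T \times T'$. The general case follows since $T \times T'$ is
proper and every finite subset lies in a product of finite subtrees.
\end{proof}


\section{The complex} \label{Sect:complex}

From now on the indices $i,j$ range over the field $\F_3 = \Z/3\Z$. We define two
cube complexes $K_A,K_B$ with one vertex each, and then join them by seven
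cylinders.

Let $A$ be the right-angled Artin group with nine generators $x_i,y_i,z_i$ and
relations
\begin{equation} \label{eq:rel-a}
[x_i,y_j] = 1, \qquad [z_i,x_i] = [z_i,y_{i+1}] = 1 \qquad (i,j \in \F_3).
\end{equation}
Let $K_A \sub (\R/\Z)^9$ be its Salvetti complex, the union of the coordinate
tori corresponding to sets of pairwise commuting generators. It has dimension
three. We equip $K_A$ and its universal cover $X_A$ with the length metrics
induced by the {\em maximum norm} on the unit cubes. Like every locally finite
$\CAT(0)$ cube complex with this metric, $X_A$ is injective~\cite{Mie1,Bow4}.
The distance between two vertices is an integer, namely the largest number of
pairwise disjoint hyperplanes separating them (compare~\cite{BanV,Bow4}). Put
\[
a_i := x_iy_i, \qquad v_i := x_iy_{i+1}, \qquad c_i^\pm := v_iz_i^{\pm 1}.
\]
We represent $a_i$ by the loop $t \mapsto (t,t)$ in the torus spanned by
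$x_i,y_i$, and $c_i^\pm$ by the loop $t \mapsto (t,t,\pm t)$ in the torus spanned
by $x_i,y_{i+1},z_i$. These loops have length one.

\begin{Lem} \label{Lem:diagonals}
Let $G \sub K_A$ be either the wedge of the three loops $a_i$ or one of the six
loops $c_i^\pm$, and let $T$ be the universal cover of the graph $G$. Then every
lift $\iota \colon T \to X_A$ of the inclusion is an isometric embedding with
gated image.
\end{Lem}

\begin{proof}
Let $K' \sub K_A$ be the subcomplex spanned by all the generators $x_i,y_j$ in
the first case, and by $x_i,y_{i+1},z_i$ in the second. Then $G \sub K'$, and the
coordinate projection $\pi \colon K_A \to K'$ is a $1$-Lipschitz retraction.
No further generator commutes with both $x_i$ and $y_i$, and none commutes with
all of $x_i,y_{i+1},z_i$. Therefore
\begin{equation} \label{eq:fibers}
\pi^{-1}\{p\} = \{p\} \quad
\text{for every $p \in G$ other than the vertex.}
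\end{equation}
The universal cover of $K'$ can be identified with $T^k$, where $k = 2$ or
$k = 3$, respectively, so that the metric is the maximum metric and the diagonal
covers $G$. (For $c_i^-$, reverse the third coordinate.) There is a lift
$\tilde\pi \colon X_A \to T^k$ of $\pi$ such that $\tilde\pi \circ \iota$ is the
diagonal embedding. Both maps are $1$-Lipschitz, so $\iota$ is isometric.

Let $\xi \colon [0,n] \to X_A$ be a unit speed geodesic between two vertices
of $\iota(T)$. Each of the $k$ components of $\tilde\pi \circ \xi$ is a
$1$-Lipschitz curve joining the same two vertices of $T$ at distance $n$. So the
components agree, and $\tilde\pi \circ \xi$ covers a unit speed edge path in $G$.
By~\eqref{eq:fibers} and continuity, $\xi$ covers this same edge path, and hence
$\xi$ lies in $\iota(T)$. Thus $I(p,p') \sub \iota(T)$ for vertices $p,p'$ of
$\iota(T)$. The same follows for arbitrary points, as every segment in $T$
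extends to a segment between vertices. Now apply Lemma~\ref{Lem:gated}.
\end{proof}

Next, let $K_B$ be the square complex with one vertex, six oriented loops
labeled $a_i$ and $b_j$, and nine squares corresponding to the relations
\begin{equation} \label{eq:rel-b}
a_i\,b_{i+j} = b_j\,a_{i-j} \qquad (i,j \in \F_3).
\end{equation}
The pairs of indices at the four corners of such a square are
\[
(i,j), \quad (i,i+j), \quad (i-j,j), \quad (i-j,i+j).
\]
Each of these four expressions defines a bijection of $\F_3^2$. Hence the vertex
link is the complete bipartite graph on $6+6$ vertices, and the universal cover
$X_B$ is the product of the two $6$-regular trees that cover the wedge of the
loops $a_i$ and the wedge of the loops $b_j$ (see~\cite{Wis}). We equip the
squares of $K_B$ with the {\em $l_1$-metric}. By Lemma~\ref{Lem:product}, $X_B$
is injective, and the lifts of the wedge of the loops $a_i$, as well as those
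of the single loop $a_1$, are gated trees.

We now attach to the disjoint union of $K_A$ and $K_B$ one cylinder
$G \times [0,1]$, with the $l_1$-metric, for each of the seven graphs $G$ in
Lemma~\ref{Lem:diagonals}. The end $G \times \{0\}$ is identified with
$G \sub K_A$. If $G$ is the wedge of the loops $a_i$, then $G \times \{1\}$ is
identified with the wedge of the equally labeled loops in $K_B$. If $G$ is one of
the loops $c_i^\pm$, then $G \times \{1\}$ is identified with the loop $a_1$ in
$K_B$. All identifications preserve orientation and arc length.

The result is a compact three-dimensional polyhedron $K$ with a length metric.
Let $X$ be its universal cover, a proper geodesic space, and let
$\Gam := \pi_1(K)$, based at the vertex of $K_A$. By van Kampen's theorem,
$\Gam$ has the $18$ generators $x_i,y_i,z_i,b_i,h_i^+,h_i^-$ and the defining
relations~\eqref{eq:rel-a}, \eqref{eq:rel-b}, and
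\begin{equation} \label{eq:rel-h}
h_i^\pm\, a_1\, (h_i^\pm)^{-1} = c_i^\pm \qquad (i \in \F_3),
\end{equation}
where $a_i$ and $c_i^\pm$ stand for $x_iy_i$ and $x_iy_{i+1}z_i^{\pm1}$.

\begin{Prop} \label{Prop:injective}
The space $X$ is injective and has a $\Gam$-equivariant consistent bicombing.
The copies of $X_A$ in $X$ are isometrically embedded.
\end{Prop}

\begin{proof}
All attaching maps are injective on fundamental groups. So $X$ is a tree of
spaces whose pieces are copies of $X_A$, copies of $X_B$, and bands
$T \times [0,1]$ over trees $T$. The pieces are injective, and each tree along
which two pieces are attached is gated in both, by Lemmas~\ref{Lem:product}
and~\ref{Lem:diagonals}. Enumerate the pieces so that every initial segment of
the list spans a connected part of the tree of spaces. Let $X_k$ be the union of
the first $k$ pieces, with its own length metric. Then $X_{k+1}$ is obtained
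from $X_k$ by gluing one piece along one such tree. By Lemma~\ref{Lem:gluing} and
induction, $X_k$ is injective, its pieces are gated in it, and
$X_k \sub X_{k+1}$ is isometric. Every compact subset of $X$, in particular every
path, lies in some $X_k$. Hence $X_k \sub X$ is isometric, and the proper space
$X$ is injective.

Injective spaces have geodesic bicombings satisfying~(iii), so $X$ has a convex
geodesic bicombing by Theorem~1.1 in~\cite{DesL1}. The injective hull of every
finite subset of $X$ embeds into $X$ and thus has dimension at most three.
This means that $X$ has finite combinatorial dimension. By Theorem~1.2
in~\cite{DesL1}, the convex bicombing is then reversible, consistent, and unique,
hence equivariant.
\end{proof}

Let $o \in X$ be the base point, and equip $\Gam$ with the left-invariant metric
$d(g,g') := d(go,g'o)$. It is quasi-isometric to any word metric. We write
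$|g| := d(1,g)$. The $1$-Lipschitz retractions in the proof of
Lemma~\ref{Lem:diagonals} show that
\begin{equation} \label{eq:lengths}
|a_i^k| = |k|, \qquad |v_i^kz_i^l| = \max\{|k|,|l|\} \qquad (k,l \in \Z).
\end{equation}
Furthermore $|x_i| = 1$, $|b_j| \le 3$, and $|h_i^\pm| \le 2$.

\begin{Prop} \label{Prop:helly}
$\Gam$ is a Helly group.
\end{Prop}

\begin{proof}
Let $V \sub X$ be the preimage of the two vertices of $K_A$ and $K_B$. We first
show that distances in $V$ are integers. This holds within each piece. Suppose
that it holds in $X_k$. Let $T$ be the tree along which the next piece is
attached, and let $p \in V$ lie in $X_k$ and $p' \in V$ in the new piece.
If the segment between the gates $\bar p,\bar p' \in T$ contains a vertex $m$,
then $d(p,p') = d(p,m) + d(m,p') \in \Z$ by~\eqref{eq:glued}. Otherwise
$\bar p,\bar p'$ lie in the interior of one edge. Since $p$ and $p'$ have integer
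distances to both ends of this edge, $\bar p = \bar p'$ is its midpoint, and
$d(p,\bar p),d(p',\bar p') \in \frac12 + \Z$. Again $d(p,p') \in \Z$.

The rest is the standard construction of the Helly hull
(compare~\cite{Lan,ChaCGHO}). Let $\Delta$ be the set of functions
$f \colon V \to \R$ with $f(p) + f(p') \ge d(p,p')$ for all $p,p' \in V$. The
injective hull $\E(V)$ consists of the $f \in \Delta$ satisfying
$f(p) = \sup_{p'} (d(p,p') - f(p'))$ for all $p$, with the supremum metric.
Let $H \supset V$ be the set of integer-valued functions in $\E(V)$.
Suppose that $f_\alpha \in H$ and $r_\alpha \in \Z$ satisfy
$\|f_\alpha - f_\beta\|_\infty \le r_\alpha + r_\beta$ for all $\alpha,\beta$.
Then $\inf_\alpha (f_\alpha + r_\alpha)$ is an integer-valued element of $\Delta$.
Choose a minimal integer-valued $f \in \Delta$ below it. As no value of $f$ can
be lowered by one, and distances are integers, $f \in H$. From
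$f \le f_\alpha + r_\alpha$ we get
\[
f(p) \ge \sup_{p'} \bigl( d(p,p') - f_\alpha(p') \bigr) - r_\alpha
= f_\alpha(p) - r_\alpha,
\]
so $\|f - f_\alpha\|_\infty \le r_\alpha$ for all $\alpha$. Applied to two balls,
this shows that the metric of $H$ is that of the graph obtained by joining
points at distance one. Applied to arbitrary families, it shows that this graph
is Helly.

Since $X$ is injective, the inclusion $V \sub X$ extends to an isometric
embedding of $\E(V)$ into $X$. Hence bounded subsets of $H$ are finite, and $H$
lies within finite distance of $V$. As $V$ consists of two free $\Gam$-orbits,
the natural action of $\Gam$ on $H$ is proper and cocompact.
\end{proof}


\section{Parallel lines} \label{Sect:parallel}

The following identity is the reason for the choice of the
relations~\eqref{eq:rel-a} and~\eqref{eq:rel-b}. It says that the axis of $a_1$
has a parallel, at distance $O(q)$, consisting of segments of length $q$
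of axes of conjugates of the elements $v_i$.

\begin{Prop} \label{Prop:identity}
Let $q$ be a power of\/ $3$, and let $m \ge 1$ be an integer. Then there exist
$w,w' \in \Gam$ with $|w|,|w'| \le 4q$ such that
\[
a_1^{mq} = w\; v_0^q\, v_{-1}^q\, v_{-2}^q \cdots v_{1-m}^q\; w'.
\]
\end{Prop}

\begin{proof}
Put $n := mq$. For a sequence $u \colon \Z \to \F_3$, let
\[
W(u) := a_{u(0)}\, a_{u(1)} \cdots a_{u(n-1)},
\]
and let $S$ be the shift operator, $(Su)(t) := u(t+1)$. Suppose that two
sequences $u,u'$ satisfy
\begin{equation} \label{eq:row}
(S-1)u' = (S+1)u.
\end{equation}
Then $e := u - u'$ satisfies $Se = -u-u' = u + e$, because $-1 = 2$ in $\F_3$.
Relation~\eqref{eq:rel-b} for $(i,j) = (u(t),e(t))$ therefore reads
$a_{u(t)}\, b_{e(t+1)} = b_{e(t)}\, a_{u'(t)}$. Multiplying over
$t = 0,\dots,n-1$ we obtain
\begin{equation} \label{eq:one-row}
W(u) = b_{e(0)}\, W(u')\, b_{e(n)}^{-1}.
\end{equation}

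Now let $\ell(t) := \lfloor t/q \rfloor \bmod 3$, and put
\[
u_k := (S+1)^k (S-1)^{q-k} \ell \qquad (k = 0,\dots,q).
\]
Each pair $(u_k,u_{k+1})$ satisfies~\eqref{eq:row}. Since $q$ is a power of the
characteristic, $(S \pm 1)^q = S^q \pm 1$. As $S^q\ell = \ell + 1$, the sequence
$u_0$ is constant with value $1$, and $u_q = 2\ell + 1 = 1 - \ell$. So $q$
applications of~\eqref{eq:one-row} give
\[
a_1^{mq} = \beta\; a_1^q\, a_0^q\, a_{-1}^q \cdots a_{2-m}^q\; \beta',
\]
where $\beta$ and $\beta'$ are products of $q$ letters $b_j^{\pm1}$.

Finally, every $x_i$ commutes with every $y_j$. We may thus shift the letters
$x_i$ by one block of length $q$ against the letters $y_j$:
\[
\prod_{l=0}^{m-1} a_{1-l}^q
= \prod_{l=0}^{m-1} x_{1-l}^q\, y_{1-l}^q
= x_1^q \Biggl(\, \prod_{l=0}^{m-1} x_{-l}^q\, y_{1-l}^q \Biggr) x_{1-m}^{-q}.
\]
Here $x_{-l}^q\, y_{1-l}^q = v_{-l}^q$. The result follows with
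$w := \beta x_1^q$ and $w' := x_{1-m}^{-q}\beta'$.
\end{proof}

We record an algebraic consequence. It is not needed later, but its proof is the
equivariant model for the argument in the next section.

\begin{Prop} \label{Prop:subgroup}
$\Gam$ is not isomorphic to a subgroup of a group acting properly and cocompactly
by isometries on a proper Busemann space.
\end{Prop}

\begin{proof}
Suppose that it is, and fix a point $p$ in the Busemann space. There is an $L$
such that $d(p,gp) \le L|g|$ for all $g \in \Gam$. The translation length
$\tau(g) := \lim_{n \to \infty} \frac1n\, d(p,g^np)$ is invariant under
conjugation, so $\tau(c_i^\pm) = \tau(a_1)$. By
Proposition~\ref{Prop:identity},
\[
d(p,a_1^{mq}p) \le m \max_i d(p,v_i^qp) + 8Lq.
\]
Dividing by $mq$ and letting first $q$ and then $m$ tend to infinity, we find an
$i$ with $\tau(a_1) \le \tau(v_i)$. By the Flat Torus Theorem (\cite{Bow1}, or
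Theorem~1.2 in~\cite{DesL2}), the group $\langle v_i,z_i \rangle \cong \Z^2$ acts
as a lattice of translations on an isometrically embedded normed plane. The norm
is strictly convex because geodesics are unique. Hence
$2\tau(v_i) < \tau(c_i^+) + \tau(c_i^-) = 2\tau(a_1)$, a contradiction.
\end{proof}


\section{Normed planes} \label{Sect:planes}

Fix a non-principal ultrafilter $\omega$ on the positive integers and a sequence
$0 < r_n \to \infty$. Call a sequence $g = (g_n)$ in $\Gam$ {\em admissible} if
$|g_n|/r_n$ is bounded. The corresponding asymptotic cone $Z$ consists of the
classes $[g_n]$ of admissible sequences, with
$d([g_n],[g_n']) = \lim_\omega d(g_n,g_n')/r_n$. As $\Gam$ is homogeneous, the
choice of base points is immaterial.

We use Kirchheim's metric differentiation theorem~\cite{Kir}. If
$f \colon \R^2 \to Y$ is a Lipschitz map into a metric space, then for almost
every $p \in \R^2$ there is a seminorm $N$ on $\R^2$, the {\em metric
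differential} of $f$ at $p$, such that
\begin{equation} \label{eq:md}
d(f(p+u),f(p+u')) - N(u-u') = o(\|u\|_\infty + \|u'\|_\infty)
\quad (u,u' \to 0).
\end{equation}
Recall also that the length of a Lipschitz curve is the integral of its metric
derivative.

\begin{Prop} \label{Prop:cone}
Let $\phi \colon Z \to Y$ be a bi-Lipschitz embedding into a metric space.
Then there is a norm $N$ on $\R^2$ with
\begin{equation} \label{eq:face}
N(1,0) = N(1,1) = N(1,-1)
\end{equation}
and with the following property. For every bounded set $F \sub \R^2$ and every
$\eps > 0$, there exist $r > 0$ and a map $\psi \colon F \to Y$ such that
\begin{equation} \label{eq:approx}
\bigl| r^{-1} d(\psi(u),\psi(u')) - N(u-u') \bigr| \le \eps
\quad \text{for all $u,u' \in F$.}
\end{equation}
\end{Prop}

\begin{proof}
Let $\phi$ be $L$-bi-Lipschitz. For $\gam \in \Gam$, let
$\lam(\gam) \in [0,L|\gam|]$ be the least constant such that
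\[
d\bigl( \phi[g_n], \phi[g_n\gam^{k_n}] \bigr)
\le \lam(\gam) \lim\nolimits_\omega \frac{k_n}{r_n}
\]
for all admissible sequences $(g_n)$ and all integers $k_n \ge 0$ with $k_n/r_n$
bounded. This is our substitute for the translation length. It is invariant under
conjugation, because $[g_n] = [g_nh]$ and
$[g_n(h\gam h^{-1})^{k_n}] = [g_nh\gam^{k_n}]$ for fixed $h \in \Gam$. Hence,
by~\eqref{eq:rel-h},
\begin{equation} \label{eq:lam-c}
\lam(c_i^+) = \lam(c_i^-) = \lam(a_1) =: \lam \quad \text{for all $i$.}
\end{equation}

We claim that
\begin{equation} \label{eq:lam-v}
\lam \le \lam' := \max_i \lam(v_i).
\end{equation}
Let $(g_n)$ and $(k_n)$ be as above, with $\tau := \lim_\omega k_n/r_n > 0$,
and let $M \ge 1$ be an integer. For $\omega$-almost all $n$ there is a power
$q_n$ of $3$ with $Mq_n \le k_n < 3Mq_n$, and $\lfloor k_n/q_n \rfloor$ is equal
to a fixed integer $m \ge M$. Put $\kappa := \lim_\omega q_n/r_n$, so that
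$m\kappa \le \tau$. By Proposition~\ref{Prop:identity},
\[
a_1^{k_n} = w_n\; v_0^{q_n} v_{-1}^{q_n} \cdots v_{1-m}^{q_n}\; w_n'\,
a_1^{k_n - mq_n},
\]
where $|w_n|,|w_n'| \le 4q_n$ and $0 \le k_n - mq_n < q_n$. The partial products
on the right, multiplied on the left by $g_n$, define a finite chain of points
in $Z$. The triangle inequality along its image gives
\[
d\bigl( \phi[g_n], \phi[g_na_1^{k_n}] \bigr)
\le m\kappa\lam' + 9L\kappa \le \Bigl( \lam' + \frac{9L}{M} \Bigr) \tau.
\]
As $M$ was arbitrary, this proves~\eqref{eq:lam-v}.

Fix $i$ with $\lam(v_i) \ge \lam$. For every admissible sequence $g$, define
\[
f_g \colon \R^2 \to Y, \quad f_g(s,t) :=
\phi\bigl[ g_n\, v_i^{\lfloor sr_n \rfloor} z_i^{\lfloor tr_n \rfloor} \bigr].
\]
By~\eqref{eq:lengths}, $f_g$ is $L$-bi-Lipschitz for the maximum norm. Let $\cN$
be the set of the metric differentials of all maps $f_g$, at all points where
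they exist. Every $N \in \cN$ satisfies
$L^{-1}\|\cdot\|_\infty \le N \le L\|\cdot\|_\infty$. So the closure of $\cN$,
for uniform convergence on bounded sets, is a compact set of norms. Since $v_i$
and $z_i$ commute, \eqref{eq:lam-c} shows that
$d(f_g(s,t),f_g(s+\tau,t \pm \tau)) \le \lam\tau$ for $\tau \ge 0$. Therefore
\begin{equation} \label{eq:diag}
N(1,1),\, N(1,-1) \le \lam \quad \text{for all $N \in \cN$.}
\end{equation}

Put $\mu := \sup_{N \in \cN} N(1,0)$. By Fubini's theorem, for each $g$ and almost
every $t$, the curve $s \mapsto f_g(s,t)$ has metric derivative at most $\mu$
almost everywhere and is thus $\mu$-Lipschitz. By continuity, this also holds for
$t = 0$. As $g$ was arbitrary, we get $\mu \ge \lam(v_i) \ge \lam$. Choose $N$ in
the closure of $\cN$ with $N(1,0) = \mu$. By~\eqref{eq:diag},
\[
2\lam \le 2N(1,0) \le N(1,1) + N(1,-1) \le 2\lam,
\]
which yields~\eqref{eq:face}. Finally, by~\eqref{eq:md}, every norm in $\cN$ has
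the approximation property~\eqref{eq:approx}, with $\psi(u) := f_g(p + ru)$ for
small $r$. This property passes to the closure of $\cN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:plane}]
A quasi-isometric embedding of $\Gam$ into $Y$ induces a bi-Lipschitz embedding
of $Z$ into an ultralimit $Y_\omega$ of the spaces $(Y,r_n^{-1}d)$. Let $N$ be
the norm that Proposition~\ref{Prop:cone} provides for this embedding.
By~\eqref{eq:face} it is not strictly convex. Given $\eps > 0$, let $F$ be a
finite $\eps$-dense subset of the unit ball of $N$, and choose $r$ and
$\psi \colon F \to Y_\omega$ as in~\eqref{eq:approx}. Represent the finitely many
points $\psi(u)$ by sequences $\psi_n(u)$ in $Y$. For $\omega$-almost all $n$,
we have $rr_n \ge 1/\eps$ and
\[
\bigl| (rr_n)^{-1} d(\psi_n(u),\psi_n(u')) - N(u-u') \bigr| \le 2\eps
\quad \text{for all $u,u' \in F$.}
\]
Hence the unit ball of $N$ is an asymptotic subset of $Y$. The last assertion now
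follows from Theorem~1.1 in~\cite{Des}, which extends Proposition~10.22
in~\cite{Kle}. It states that a proper space with a bicombing and cocompact
isometry group contains an isometric copy of every finite-dimensional normed
space whose unit ball is an asymptotic subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Let $\Gam$ and $X$ be as in Sect.~\ref{Sect:complex}. The action by deck
transformations is free, proper, and cocompact, and $X$ has the asserted
properties by Proposition~\ref{Prop:injective}. The group is Helly by
Proposition~\ref{Prop:helly}, and Helly groups are biautomatic~\cite{ChaCGHO}.

Any four points of a $\CAT(0)$ space satisfy the quadrilateral inequality
\begin{equation} \label{eq:quad}
d(p_1,p_3)^2 + d(p_2,p_4)^2 \le
d(p_1,p_2)^2 + d(p_2,p_3)^2 + d(p_3,p_4)^2 + d(p_4,p_1)^2.
\end{equation}
(It holds in the Euclidean plane and carries over by Proposition~II.1.11
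in~\cite{BriH}.) Suppose that $Z$ has a bi-Lipschitz embedding into a $\CAT(0)$
space. By~\eqref{eq:approx}, the norm $N$ of Proposition~\ref{Prop:cone}
satisfies~\eqref{eq:quad} as well. For the points $(0,0)$, $(1,1)$, $(2,0)$,
$(1,-1)$, this and~\eqref{eq:face} give
\[
4N(1,0)^2 + 4N(0,1)^2 \le 4N(1,0)^2,
\]
which is impossible. Since asymptotic cones of $\CAT(0)$ spaces are $\CAT(0)$,
both assertions of~(1) follow.

A Busemann space is uniquely geodesic, and its geodesics form a bicombing. It
cannot contain a normed plane that fails to be strictly convex. So~(2) follows
from Theorem~\ref{Thm:plane}.
\end{proof}


\section{Distortion of balls} \label{Sect:dist}

For $\CAT(0)$ targets the argument can be carried out at finite scales, without
ultralimits or differentiation. Let $B_R$ denote the closed ball of radius $R$
about the identity in $\Gam$.

\begin{Thm} \label{Thm:distortion}
There is a constant $c > 0$ with the following property. Let $R \ge 16$, and let
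$\phi$ be a map from $B_R$ into a $\CAT(0)$ space such that
\[
d(g,g') \le d(\phi(g),\phi(g')) \le D\, d(g,g')
\quad \text{for all $g,g' \in B_R$.}
\]
Then $D \ge c \sqrt{\log R/\log\log R}$.
\end{Thm}

\begin{proof}
Put $M := \lceil 60D^2 \rceil$, $k := \lceil 2D^2 \rceil$, and
$n_0 := (9M)^{k+1}$. We show that $R < 4n_0$. This gives
$\log R \le CD^2\log(2D)$ for an absolute constant $C$, and the result follows.

For $g \in \Gam$ and $n \ge 1$ with $g,ga_1^n \in B_R$, let
\[
s(g,n) := \frac1n\, d(\phi(g),\phi(ga_1^n)).
\]
By~\eqref{eq:lengths}, $1 \le s(g,n) \le D$. We claim that if $n \ge 9M^2$ and
$|g| + 2n \le R$, then there is a pair $(g',n')$ such that
\begin{equation} \label{eq:step}
d(g,g') \le 2n, \qquad \frac{n}{9M} \le n' \le \frac{n}{2}, \qquad
s(g',n')^2 \ge s(g,n)^2 + \frac12.
\end{equation}

Let $q$ be the power of $3$ with $Mq \le n < 3Mq$. Put $m := \lfloor n/q \rfloor$,
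$n' := (q-1)/2$, and $s := s(g,n)$. Then
$n/2 \ge q > n' \ge q/3 > n/(9M) \ge M$. All group elements used below are within
distance $n + 5q + 2 \le 2n$ of $g$, so they belong to $B_R$. By
Proposition~\ref{Prop:identity}, $g$ is joined to $ga_1^n$ by $m$ steps of the
form $v_i^q$ and three further steps of total length at most $9q$. Hence there
exist $\gam \in \Gam$ and $i \in \F_3$ such that
\[
d(\phi(\gam),\phi(\gam v_i^q)) \ge \frac{sn - 9Dq}{m}
\ge \Bigl( s - \frac{9D}{M} \Bigr) q.
\]
Since $2n' = q-1$ and $q \ge M$, it follows that
\[
d(\phi(\gam),\phi(\gam v_i^{2n'}))
\ge \Bigl( s - \frac{10D}{M} \Bigr) 2n' > 0.
\]
Apply~\eqref{eq:quad} to the images of the four points
\[
\gam, \quad \gam(c_i^+)^{n'}, \quad \gam v_i^{2n'}, \quad \gam(c_i^-)^{n'}.
\]
The second and fourth of them are at distance $2n'$. So the image of one of the
four sides has length at least $n'\sqrt{(s - 10D/M)^2 + 1}$. This side joins some
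$\gam'$ to $\gam'(c_i^\pm)^{n'}$. Put $g' := \gam' h_i^\pm$.
By~\eqref{eq:rel-h}, $g'$ and $g'a_1^{n'}$ are within distance $2$ of the
endpoints of this side. As $n' \ge M$, the number $s' := s(g',n')$ satisfies
\[
\Bigl( s' + \frac{4D}{M} \Bigr)^2 \ge \Bigl( s - \frac{10D}{M} \Bigr)^2 + 1.
\]
Using $s,s' \le D$ and $M \ge 60D^2$, we conclude that
\[
(s')^2 \ge s^2 + 1 - \frac{28D^2}{M} - \frac{16D^2}{M^2} \ge s^2 + \frac12.
\]
This proves~\eqref{eq:step}.

Now suppose that $R \ge 4n_0$. Starting from the pair $(1,n_0)$, we can apply the
claim $k$ times. Indeed, the condition $|g| + 4n \le R$ is preserved, and
$n \ge (9M)^2$ before each step. The last pair satisfies
$s(g,n)^2 \ge 1 + k/2 > D^2$, a contradiction.
\end{proof}


\end{document}
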